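\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}

\title{Undecidability of uniruledness in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
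Let $p$ be a prime.
We prove that no algorithm decides whether a variety over $\Fp$
of a fixed, sufficiently large dimension is uniruled.
The proof attaches to each system of quadratic forms over $\Fp(S)$
an Artin--Schreier covering of an affine space,
which is uniruled exactly when the system has a nontrivial zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an algebraic variety.
The first question in the birational classification of $X$ is whether it is uniruled
(our conventions are in Section \ref{subsec:uniruled}).
In characteristic $0$, a smooth projective variety is uniruled
if and only if its canonical class is not pseudo-effective \cite{BDPP},
and the non-vanishing conjecture says that this is equivalent to the vanishing of all plurigenera.
Wherever the latter criterion holds, it gives an algorithm over $\overline{\mathbb{Q}}$:
one searches simultaneously for a covering family of rational curves and for a pluricanonical form.
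In characteristic $p > 0$ a covering family may be inseparable,
and then pluricanonical forms are no obstruction.

We ask whether some other effective criterion for uniruledness exists in characteristic $p$.
We show that none does, even for varieties defined over the prime field.

\subsection{Previous research}

Shioda \cite{Sh74} found unirational surfaces of general type among the Fermat surfaces.
He later conjectured a cohomological criterion \cite{Sh77}:
a simply connected surface should be unirational
if and only if its Picard number equals its second Betti number.
Cohomology does give necessary conditions,
and Riedl--Woolf \cite{RW} proved that general complete intersections
with nef canonical class are not uniruled.
Shioda's criterion, however, was disproved by Church.

\begin{thm}[Church \cite{Ch}]
For infinitely many $p$ there is a simply connected smooth projective surface over $\Fpbar$
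whose Picard number equals its second Betti number and which is not uniruled.
\end{thm}

Church's obstruction comes from symmetric differentials of a special shape.
This leaves open the possibility that a longer list of computable obstructions
characterizes uniruledness.

Some problems about sections of a given fibration are known to be undecidable.
Kim--Roush \cite{KR} proved this for rational sections over the complex projective plane.
Over the projective line in characteristic $p$ we have the following.

\begin{thm}[Pheidas \cite{Ph91} for $p > 2$, Videla \cite{Vid} for $p = 2$] \label{thm:PV}
There is a finite system of polynomial equations over the rational function field $\Fp(S)$,
in a parameter $c$ and unknowns $\xi_1, \dots, \xi_\nu$,
such that the set of $c \in \Fp(S)$ for which it has a solution in $\Fp(S)^\nu$ is not recursive.
\end{thm}

(These papers interpret addition of positive integers and the relation $m' \in p^{\mathbb{N}} m$
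existentially in $\Fp(S)$, with $m$ represented by the elements of valuation $m$.
Multiplication is then existentially definable by \cite{Ph87}.
The form stated here results from applying this to a non-recursive Diophantine set \cite{Mat}.
See \cite[Section 2]{ES} for a summary.)

Eisentr\"ager--Shlapentokh \cite{ES} extended the undecidability
to all function fields of characteristic $p$ not containing $\Fpbar$.
The earlier work closest to ours in its general plan is that of Boege--Yashfe \cite{BY}.
They also reduce Diophantine equations over $\Fp(S)$ to a problem over algebraically closed fields,
namely the recognition of algebraic matroids.
Their method is based on the group configuration theorem and is not used here.

\subsection{Our results}

We fix a prime $p$; the case $p = 2$ is allowed.
Varieties are given to an algorithm by their equations.

\begin{thm} \label{thm:main}
There is an integer $n_0 = n_0(p)$ such that, for every $n \geq n_0$,
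no algorithm decides whether a smooth affine variety of dimension $n$ over $\Fp$ is uniruled.
The same holds for geometrically integral hypersurfaces in $\bP^{n+1}_{\Fp}$.
\end{thm}

The hypersurfaces are allowed to be singular.
Since uniruledness is a birational property, resolution of singularities would give
the same statement for smooth projective varieties.
We do not prove that case unconditionally.

Theorem \ref{thm:main} comes from an exact criterion for one class of varieties.
Let $R = \Fp[T, T^{-1}]$, with the involution $T^* = T^{-1}$.
For a matrix $b$ over $R$, let $b^*$ be its conjugate transpose.
A nonzero column vector $a \in R^n$ is \emph{isotropic} for a finite set $B \subset M_n(R)$
if $a^* b a = 0$ for all $b \in B$, and $B$ is \emph{isotropic} if it has such a vector.
In Definition \ref{def:X} we write down, for each $B$ and each integer $g \geq 0$,
a smooth affine variety $X_g(B)$ over $\Fp$ that is finite \'etale over $\bA^n$.

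\begin{thm} \label{thm:criterion}
Let $n \geq 1$ and $g \geq 0$, let $B \subset M_n(R)$ be finite, and put $X = X_g(B)$.
The following are equivalent.
\begin{enumerate}
\item \label{item:uniruled} $X$ is uniruled.
\item \label{item:curve} Over some algebraically closed field of characteristic $p$,
there is a nonconstant rational map to $X$ from a smooth projective curve of genus at most $g$.
\item \label{item:isotropic} $B$ is isotropic.
\end{enumerate}
\end{thm}

The same varieties show that properties stronger than uniruledness,
such as rational connectedness, are undecidable as well.

\begin{thm} \label{thm:between}
Let $\cP$ be a property of positive-dimensional varieties over $\Fp$.
Suppose that every purely inseparably unirational variety has $\cP$,
and that every variety having $\cP$ is uniruled.
Then no algorithm decides $\cP$ for smooth affine varieties over $\Fp$.
\end{thm}

\begin{cor} \label{cor:main}
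\begin{enumerate}
\item \label{item:degree}
For $n \geq n_0$, there is no computable function $\delta$ such that
every $\Fpbar$-point of every uniruled hypersurface of degree $d$ in $\bP^{n+1}_{\Fp}$
lies on a rational curve of degree at most $\delta(d)$ on that hypersurface.
\item \label{item:Galois}
No algorithm decides whether two finitely generated fields of characteristic $p$
have isomorphic perfect closures,
or whether they have isomorphic absolute Galois groups.
\end{enumerate}
\end{cor}

\medskip

Section \ref{sec:prelim} fixes notation for additive polynomials
and shows that isotropy is undecidable.
In Section \ref{sec:coverings} we construct $X_g(B)$
and obtain a covering family of rational curves from an isotropic vector.
Section \ref{sec:curves} contains the main step, which goes in the opposite direction:
we extract an isotropic vector from a curve of bounded genus and arbitrary degree.
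The results above are proved in Section \ref{sec:proof},
and Section \ref{sec:examples} gives examples in dimensions $2$ and $3$.

Our coverings are higher-dimensional analogues of the curves of
van der Geer--van der Vlugt \cite{GV}.
We use Ore's adjoint of an additive polynomial \cite{Ore},
reduced bases as in Mahler's geometry of numbers \cite{Mah},
and a count of zeros of differentials as in Mason's method \cite{Mas}.
The use of traces of quaternions of norm $1$ in Lemma \ref{lem:traces}
is an idea of Poonen \cite{Poo}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Uniruled varieties} \label{subsec:uniruled}

A \emph{variety} is a geometrically integral separated scheme of finite type over a field.
A variety $X$ of dimension $n \geq 1$ is \emph{uniruled} if, over the algebraic closure,
there is a dominant rational map $Y \times \bP^1 \dashrightarrow X$ with $\dim Y = n - 1$.
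This map need not be separable.
Its restriction to a general line $\{y\} \times \bP^1$ is nonconstant.

We write $L^{\perf}$ for the perfect closure of a field $L$.
A variety $X$ of dimension $n$ over $\Fp$ is \emph{purely inseparably unirational}
if $\Fp(X)$ has a finite purely inseparable extension that is purely transcendental over $\Fp$.
This is equivalent to $\Fp(X)^{\perf} \cong \Fp(u_1, \dots, u_n)^{\perf}$.
Such a variety is unirational, hence rationally connected and uniruled.
We refer to \cite[Chapter IV]{Ko} for these notions.

\subsection{Additive polynomials and adjoints} \label{subsec:adjoint}

For $0 \neq a \in R$, let $\deg a \in \bZ$ be the largest exponent of $T$ occurring in $a$.
We put $\deg 0 = -\infty$ and $p^{-\infty} = 0$.

Let $K$ be a perfect field of characteristic $p$.
Its additive group is an $R$-module, with $T$ acting by $f \mapsto f^p$.
We denote the action of $a \in R$ by $f \mapsto a(f)$,
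and use the same notation for matrices acting on column vectors.
Write $f \sim f'$ if $f - f' = z^p - z$ for some $z \in K$.
Since $f f'^p = (f^{1/p} f')^p \sim f^{1/p} f'$, we have
\begin{equation} \label{eq:adjoint}
\langle x, b(y) \rangle \sim \langle b^*(x), y \rangle
\end{equation}
for every rectangular matrix $b$ over $R$, where $\langle x, y \rangle = \sum_i x_i y_i$.

For $b \in M_n(R)$ and $x \in K^n$, put $\Phi_b(x) = \langle x, b(x) \rangle$.
Formula \eqref{eq:adjoint} gives
\begin{gather}
\Phi_b(x) \sim \Phi_{b^*}(x), \qquad \Phi_b(A(e)) \sim \Phi_{A^* b A}(e), \label{eq:substitute} \\
\Phi_b(x + y) \sim \Phi_b(x) + \Phi_b(y) + \langle x, (b + b^*)(y) \rangle, \label{eq:polar}
\end{gather}
for $x, y \in K^n$, $e \in K^r$, and any $n \times r$ matrix $A$ over $R$.

Let $h = b + b^*$, and write $h = \sum_m h_m T^m$ with $h_m \in M_n(\Fp)$.
Define a polynomial, depending $\Fp$-linearly on $h$, by
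\[
\varphi_h = \sum_{m \geq 1} \sum_{i,j} (h_m)_{ij}\, x_i x_j^{p^m}
 + \sum_{i < j} (h_0)_{ij}\, x_i x_j
 + \sum_i \tfrac{1}{2} (h_0)_{ii}\, x_i^2,
\]
where the last sum is omitted if $p = 2$.

\begin{lem} \label{lem:phi}
Let $b \in M_n(R)$ and $h = b + b^*$.
\begin{enumerate}
\item \label{item:compare}
There is a linear form $\ell_b$ over $\Fp$ such that
$\Phi_b(x) \sim \varphi_h(x) + \ell_b(x)$ for all $K$ and all $x \in K^n$.
\item \label{item:nontrivial}
If $h \neq 0$, then $\varphi_h$ is not of the form $z^p - z$ with $z \in \Fpbar(x_1, \dots, x_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item:compare})
Write $b = \sum_m b_m T^m$, so that $h_m = b_m + {}^t b_{-m}$.
Apply the first relation of \eqref{eq:substitute} to each term with $m < 0$.
If $p$ is odd we obtain $\Phi_b \sim \varphi_h$.
If $p = 2$ there remains $\sum_i (b_0)_{ii} x_i^2 \sim \sum_i (b_0)_{ii} x_i$.

(\ref{item:nontrivial})
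We have $h_{-m} = {}^t h_m$, and the diagonal of $h_0$ vanishes if $p = 2$.
The monomials in the definition of $\varphi_h$ are distinct, so $\varphi_h \neq 0$.
None of them is a $p$-th power.
If $\varphi_h = z^p - z$, then $z$ is integral over the polynomial ring,
hence is a nonconstant polynomial.
The homogeneous part of top degree of $\varphi_h$ is then a $p$-th power, which is impossible.
\end{proof}

\subsection{Undecidability of isotropy}

From now on $S = T + T^{-1}$.
Thus $F_0 = \Fp(S)$ is the fixed field of $*$ in $\Fp(T)$.

We recall two facts on quaternion algebras over the global field $F_0$
(\cite[Chapitre III, Th\'eor\`emes 3.1 and 3.8]{Vig}).
Every finite set of places of even cardinality is the ramification set of a quaternion algebra.
A separable quadratic extension of $F_0$ embeds in a quaternion algebra
if and only if no place of the ramification set splits in it.
Fix once and for all two quaternion algebras $\bH$ and $\bH'$ over $F_0$
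with nonempty disjoint ramification sets $\Sigma$ and $\Sigma'$.
They are division algebras.

\begin{lem}[cf.\ \cite{Poo}] \label{lem:traces}
Every $\xi \in F_0$ can be written as $\Trd q + \Trd q'$,
where $q \in \bH$ and $q' \in \bH'$ have reduced norm $1$.
\end{lem}

\begin{proof}
For $v \in \Sigma \cup \Sigma'$, let $k_v$ be the residue field.
In the quadratic extension of $k_v$, an element of order $\# k_v + 1$
has norm $1$ and does not lie in $k_v$.
Let $Z^2 - u_v Z + 1$ be its minimal polynomial.
By weak approximation we can write $\xi = u + u'$,
where $u$ is integral with residue $u_v$ at each $v \in \Sigma$,
and $u'$ is integral with residue $u_v$ at each $v \in \Sigma'$.
Then $Z^2 - u Z + 1$ is separable and is irreducible over the completion at each $v \in \Sigma$.
Hence it has a root $q \in \bH$, and $\Trd q = u$, $\Nrd q = 1$.
We find $q'$ in the same way.
\end{proof}

\begin{lem} \label{lem:quadrics}
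Given finitely many quadratic forms in $n$ variables over $F_0$,
one can compute a finite set $B \subset M_n(R)$ that is isotropic
if and only if the forms have a nontrivial common zero in $F_0^n$.
\end{lem}

\begin{proof}
We may assume that the coefficients lie in $\Fp[S] \subset R$.
Let $B$ consist of the upper triangular matrices $b_Q$ representing the given forms $Q$,
and of all the matrices $E_{ij} - E_{ji}$, where the $E_{ij}$ are the matrix units.
A nontrivial common zero, scaled to lie in $\Fp[S]^n$, is isotropic for $B$.

Conversely, let $a$ be isotropic, with $a_j \neq 0$.
Since $a_i^* a_j = a_j^* a_i$ for all $i$, the vector $w = a / a_j$ lies in $F_0^n$.
Moreover $a_j^* a_j Q(w) = a^* b_Q a = 0$ for every $Q$.
\end{proof}

\begin{prop} \label{prop:isotropy}
There is an integer $n_0$ such that no algorithm decides
whether a finite subset of $M_{n_0}(R)$ is isotropic.
\end{prop}

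\begin{proof}
Take the system of Theorem \ref{thm:PV}.
After adding unknowns, we may assume that each of its equations $f(c, \xi_1, \dots, \xi_\nu) = 0$
has degree at most $2$ in the $\xi_i$.
Given $c \in F_0$, consider the following quadratic forms in
$w \in F_0$, $q_i \in \bH$, $q'_i \in \bH'$ ($1 \leq i \leq \nu$):
\[
\Nrd q_i - w^2, \qquad \Nrd q'_i - w^2, \qquad
w^2 f \Bigl( c, \Bigl( \frac{\Trd q_i + \Trd q'_i}{w} \Bigr)_{i} \Bigr).
\]
They have $n_0 = 8 \nu + 1$ variables over $F_0$.
A nontrivial common zero has $w \neq 0$, because $\bH$ and $\bH'$ are division algebras,
and so it gives a solution of the system.
Conversely, a solution gives a common zero with $w = 1$ by Lemma \ref{lem:traces}.
Now apply Lemma \ref{lem:quadrics}.
\end{proof}

\section{Artin--Schreier coverings and isotropic vectors} \label{sec:coverings}

\subsection{The coverings}

For $n \geq 1$ and $g \geq 0$, put
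\[
N = N(n, g) = 2 n^2 + 2 n + g + 5 .
\]

\begin{defn} \label{def:X}
For a finite set $B \subset M_n(R)$, let $\cH$ be the $\Fp$-vector space spanned by the matrices
\[
T^j b + (T^j b)^* \qquad (b \in B, \ -N \leq j \leq N).
\]
Choose a basis $h^{(1)}, \dots, h^{(m)}$ of $\cH$.
We define $X_g(B) \subset \bA^{n + m}_{\Fp}$ by the equations
\[
z_\mu^p - z_\mu = \varphi_{h^{(\mu)}}(x_1, \dots, x_n) \qquad (1 \leq \mu \leq m).
\]
\end{defn}

The projection $X_g(B) \to \bA^n$ is a $(\bZ/p\bZ)^m$-torsor, so $X_g(B)$ is smooth and affine.
It is geometrically connected by Lemma \ref{lem:phi}(\ref{item:nontrivial}) and Artin--Schreier theory.
Its equations can be computed from $B$ and $g$.

\subsection{Rational curves from an isotropic vector}

\begin{lem} \label{lem:linear}
Let $E$ be a perfect field of characteristic $p$, and let $t$ be transcendental over $E$.
Let $\kappa_\mu, \psi_\mu \in E$, and let $z_1, \dots, z_m$ be elements of an extension of $E(t)$ with
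\[
z_\mu^p - z_\mu = \kappa_\mu t + \psi_\mu \qquad (1 \leq \mu \leq m).
\]
Then $E(t, z_1, \dots, z_m) = E'(u)$ for a finite extension $E'$ of $E$
and an element $u$ transcendental over $E'$.
If the $\kappa_\mu$ are linearly independent over $\Fp$, then $E' = E$.
\end{lem}

\begin{proof}
Assume first that the $\kappa_\mu$ are independent.
We use induction on $m$, the case $m = 0$ being trivial.
The first equation gives $t \in E(z_1)$.
For $\mu \geq 2$ put $c_\mu = \kappa_\mu / \kappa_1$ and $z'_\mu = z_\mu - c_\mu^{1/p} z_1$. Then
\[
(z'_\mu)^p - z'_\mu = (c_\mu^{1/p} - c_\mu) z_1 + (\psi_\mu - c_\mu \psi_1).
\]
The map $c \mapsto c^{1/p} - c$ is $\Fp$-linear with kernel $\Fp$,
and $1, c_2, \dots, c_m$ are independent.
Hence the new coefficients of $z_1$ are independent,
and the induction hypothesis applies with $z_1$ in place of $t$.

In general, after an invertible $\Fp$-linear change of the $z_\mu$,
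the elements $\kappa_1, \dots, \kappa_\rho$ are independent and the other $\kappa_\mu$ vanish.
Apply the first case over the perfect field $E' = E(z_{\rho + 1}, \dots, z_m)$.
\end{proof}

\begin{prop} \label{prop:ruling}
Let $a$ be an isotropic vector for $B$, and put $X = X_g(B)$.
\begin{enumerate}
\item \label{item:ruling} $X$ is uniruled.
\item \label{item:inseparable}
If $h a \neq 0$ for every nonzero $h \in \cH$, then $X$ is purely inseparably unirational.
\end{enumerate}
\end{prop}

\begin{proof}
We may divide $a$ by the greatest common divisor of its entries.
As $R$ is a principal ideal domain, $a$ is then the first column
of a matrix $(a \mid A') \in \mathrm{GL}_n(R)$.
In $K = \Fp(x_1, \dots, x_n)^{\perf}$, define $t \in K$ and $y \in K^{n-1}$ by
\[
x = a(t) + A'(y).
\]
Put $E = \Fp(y_1, \dots, y_{n-1})^{\perf}$.
Then $K = E(t)^{\perf}$, so $t, y_1, \dots, y_{n-1}$ are algebraically independent.

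Write $h^{(\mu)} = c_\mu + c_\mu^*$, where $c_\mu$ is an $\Fp$-linear combination of the matrices $T^j b$.
Then $a^* c_\mu a = 0$, and \eqref{eq:adjoint}--\eqref{eq:polar} give
\[
\Phi_{c_\mu}(x) \sim t \cdot (a^* h^{(\mu)} A')(y) + \Phi_{c_\mu}(A'(y)).
\]
Since $t^{p^j} \sim t$ for all $j$, a linear form in $x$ over $\Fp$
is equivalent to an element of $\Fp t + E$.
By Lemma \ref{lem:phi}(\ref{item:compare}) we obtain
\[
\varphi_{h^{(\mu)}}(x) \sim \kappa_\mu t + \psi_\mu,
\qquad \kappa_\mu \in (a^* h^{(\mu)} A')(y) + \Fp, \quad \psi_\mu \in E.
\]
After translating the $z_\mu$ by elements of $K$, we can apply Lemma \ref{lem:linear}.
It gives $\Fp(X)^{\perf} = E'(u)^{\perf}$.
Hence $\Fp(X) \subset E_1(u^{1/p^e})$ for some $e \geq 0$
and some finitely generated subfield $E_1 \subset E'$ of transcendence degree $n - 1$.
This proves (\ref{item:ruling}).

Under the assumption of (\ref{item:inseparable}), let $0 \neq h \in \cH$.
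Then $a^* h = (h a)^* \neq 0$ and $a^* h a = 0$, so $a^* h A' \neq 0$.
Therefore $(a^* h A')(y) \notin \Fp$.
It follows that the $\kappa_\mu$ are independent over $\Fp$, and so $E' = E$.
\end{proof}

\section{Curves of bounded genus on the coverings} \label{sec:curves}

In this section $k$ is an algebraically closed field of characteristic $p$,
and $C$ is a smooth projective curve over $k$ of genus at most $g$.
We put $L = k(C)$ and $K = L^{\perf}$.

The divisors of zeros and of poles of a function or a differential
are denoted by $(\,\cdot\,)_0$ and $(\,\cdot\,)_\infty$.
Divisors may have rational coefficients, so that $(f)_\infty$ is defined for every $f \in K$.
The \emph{height} $\hgt(f) = \deg (f)_\infty$ depends only on the class of $f$ in the $R$-module $K/k$.
It is positive for $f \notin k$, and at least $1$ for $f \in L \setminus k$. We have
\begin{equation} \label{eq:height}
\hgt(f + f') \leq \hgt(f) + \hgt(f'), \qquad \hgt(a(f)) = p^{\deg a} \hgt(f) \quad (a \in R).
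\end{equation}
The second formula holds because the top term of $a$ dominates at every pole of $f$.
In particular $K/k$ is torsion-free.

\subsection{Reduced bases}

\begin{lem} \label{lem:basis}
Let $V \subset K/k$ be a finitely generated $R$-submodule of rank $r \geq 1$.
There are $e_1, \dots, e_r \in L$ whose classes form a basis of $V$ and which satisfy the following.
\begin{enumerate}
\item \label{item:independent}
The differentials $d e_1, \dots, d e_r$ are linearly independent over $\Fp$.
\item \label{item:orthogonal}
For all $a_1, \dots, a_r \in R$,
\[
\hgt \Bigl( \sum_\alpha a_\alpha(e_\alpha) \Bigr)
\geq \frac{1}{p r} \max_\alpha \, p^{\deg a_\alpha} \hgt(e_\alpha).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We first replace the height by an ultrametric norm.
For $s \in \bZ$, let $V_s$ be the $\Fp$-span of the elements of $V$ of height at most $p^s$.
Put $\| v \| = \inf \{ p^s \mid v \in V_s \}$.
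Then $\| v + v' \| \leq \max(\| v \|, \| v' \|)$ and $\| T(v) \| = p \| v \|$.
We claim that
\begin{equation} \label{eq:norm}
p^{-1} \| v \| \leq \hgt(v) \leq r \| v \| .
\end{equation}
The first inequality is clear.
For the second, let $v$ be a finite sum of elements $v_\iota$ of height at most $p^s$.
Let $O \subset \Fp(T)$ be the discrete valuation ring of rational functions of degree at most $0$.
The $O$-submodule of $V \otimes_R \Fp(T)$ generated by the $v_\iota$ is free of rank at most $r$.
By Nakayama's lemma it is generated by at most $r$ of the $v_\iota$.
Thus there is a relation $a(v) = \sum a_\iota(v_\iota)$ with at most $r$ terms on the right,
where $a, a_\iota \in R$, $a \neq 0$, and $\deg a_\iota \leq \deg a$.
Now \eqref{eq:height} gives $\hgt(v) \leq r p^s$, which proves the claim.
In particular $\| v \| \in p^{\bZ}$ for $v \neq 0$.

The module $V$ is free.
Applying a power of $T$ to any basis, we get a basis represented by elements of $L$.
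The members of such a basis have norm at least $1/r$ by \eqref{eq:norm}.
So among these bases there is one, $e_1, \dots, e_r$, for which $\prod_\alpha \| e_\alpha \|$ is minimal.

(\ref{item:independent})
Suppose that $e = \sum c_\alpha e_\alpha$ satisfies $d e = 0$, with $c_\alpha \in \Fp$ not all zero.
Then $e^{1/p} \in L$.
Among the indices $\beta$ with $c_\beta \neq 0$, choose one for which $\| e_\beta \|$ is largest.
Replacing $e_\beta$ by $e^{1/p}$ gives another basis,
and $\| e^{1/p} \| \leq p^{-1} \| e_\beta \|$.
This contradicts minimality.

(\ref{item:orthogonal})
We may assume that the $a_\alpha$ are not all zero.
Put $\lambda = \max_\alpha p^{\deg a_\alpha} \| e_\alpha \|$.
By \eqref{eq:norm}, it suffices to show that $\| \sum a_\alpha(e_\alpha) \| \geq \lambda$.
Suppose not.
Let $\Lambda$ be the set of indices at which the maximum is attained,
and let $c_\alpha$ be the leading coefficient of $a_\alpha$ for $\alpha \in \Lambda$.
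All other terms of $\sum a_\alpha(e_\alpha)$ have norm less than $\lambda$, so
\[
\Bigl\| \sum_{\alpha \in \Lambda} c_\alpha T^{\deg a_\alpha}(e_\alpha) \Bigr\| < \lambda .
\]
Choose $\beta \in \Lambda$ with $\deg a_\beta$ smallest.
Then $e' = \sum_{\alpha \in \Lambda} c_\alpha T^{\deg a_\alpha - \deg a_\beta}(e_\alpha)$
lies in $L$ and satisfies $\| e' \| < \| e_\beta \|$.
Replacing $e_\beta$ by $e'$ again contradicts minimality.
\end{proof}

\subsection{A local estimate}

We will use the following property of the Moore determinant (\cite[Section 1.3]{Go}):
if $\lambda_1, \dots, \lambda_l \in k$ are linearly independent over $\Fp$,
then the matrix $(\lambda_\iota^{p^i})$, where $i$ runs over $l$ consecutive integers, is invertible.

\begin{lem} \label{lem:local}
Let $r \leq n$.
Let $\omega_1, \dots, \omega_r$ be rational differentials on $C$ that are linearly independent over $\Fp$,
and let $\Omega$ be their $\Fp$-span.
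Let $f_1, \dots, f_r \in L$ and $P \in C$, and suppose that $d := - \min_\alpha \ord_P f_\alpha$ is positive.
Then any set of $n^2$ consecutive positive integers contains an $i$ such that
\[
\ord_P \Bigl( \sum_\alpha f_\alpha^{p^i} \omega_\alpha \Bigr)
\leq \max_{0 \neq \omega \in \Omega} \ord_P \omega - p^i d .
\]
\end{lem}

\begin{proof}
Fix a uniformizer $\pi$ at $P$.
Choose a basis $(u_\iota)$ of the $\Fp$-span of the $f_\alpha$
that is compatible with the filtration by $\ord_P$.
Then the leading coefficients $\lambda_\iota \in k$ of those $u_\iota$ having a given order
are linearly independent over $\Fp$, and the smallest order of a $u_\iota$ is $-d$.
Write $f_\alpha = \sum_\iota c_{\alpha \iota} u_\iota$ with $c_{\alpha \iota} \in \Fp$,
and put $\omega'_\iota = \sum_\alpha c_{\alpha \iota} \omega_\alpha$. Then
\[
\theta_i := \sum_\alpha f_\alpha^{p^i} \omega_\alpha = \sum_\iota u_\iota^{p^i} \omega'_\iota .
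\]
For each $\iota$ some $c_{\alpha \iota}$ is nonzero, so $\omega'_\iota \in \Omega \setminus \{0\}$.

For each integer $o$ occurring as the order of some $u_\iota$, put
\[
\beta_o = \min \{ \ord_P \omega'_\iota \mid \ord_P u_\iota = o \}.
\]
The affine functions $y \mapsto \beta_o + o y$ have distinct slopes, and there are at most $n$ of them.
Their minimum is attained by two different functions for at most $n - 1$ real values of $y$,
and the set where a given function is the strict minimum is an interval.
Since $n^2 - (n - 1) > n (n - 1)$, there are an order $o$ and $n$ consecutive integers $i$ in the given set
such that $\beta_o + o p^i$ is the strict minimum for each of them.

For these $i$, the coefficient of $\pi^{\beta_o + o p^i} d\pi$ in $\theta_i$ is
\[
\sum_{\ord_P u_\iota = o} \gamma_\iota \lambda_\iota^{p^i},
\]
where $\gamma_\iota$ is the coefficient of $\pi^{\beta_o} d\pi$ in $\omega'_\iota$.
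The $\gamma_\iota$ do not depend on $i$ and are not all zero.
By the property of the Moore determinant, this sum is nonzero for one of these $i$.
For that $i$ we have $\ord_P \theta_i = \beta_o + o p^i \leq \beta_{-d} - d p^i$.
\end{proof}

\subsection{An isotropic vector from a curve}

\begin{prop} \label{prop:key}
Let $x \in L^n \setminus k^n$.
There is a nonzero $a \in R^n$ with the following property.
Suppose that $b \in M_n(R)$ and that, for every integer $j$ with $|j| \leq N(n, g)$,
the element $\Phi_{T^j b}(x) \in K$ is equivalent to an $\Fp$-linear combination of $x_1, \dots, x_n$.
Then $a^* b a = 0$.
\end{prop}

\begin{proof}
Let $V \subset K/k$ be the $R$-module generated by $x_1, \dots, x_n$.
Its rank $r$ satisfies $1 \leq r \leq n$.
Take $e = {}^t(e_1, \dots, e_r)$ as in Lemma \ref{lem:basis},
numbered so that $e_1$ has the largest height. Write
\[
x = A(e) + c, \qquad A \in M_{n \times r}(R), \quad c \in k^n .
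\]
We let $a$ be the first column of $A$.
It is nonzero because the $x_i$ generate $V$.

Let $b$ be as in the statement and put $G = A^* b A$, so that $G_{11} = a^* b a$.
Every element of $k$ is equivalent to $0$.
By \eqref{eq:adjoint}--\eqref{eq:polar}, the assumption therefore implies that
\begin{equation} \label{eq:hypothesis}
\Phi_{T^j G}(e) \text{ is equivalent to an element of } k e_1 + \dots + k e_r
\qquad (|j| \leq N).
\end{equation}
Assume that $G_{11} \neq 0$.
We will construct a divisor $D$ and bound its degree from both sides.

\smallskip
\emph{Step 1: normalization.}
Define
\[
\sigma(G) = \max_{\alpha, \beta} \, p^{\deg G_{\alpha \beta}} \hgt(e_\beta).
\]
Since $\Phi_{T^j G^*}(e) \sim \Phi_{T^{-j} G}(e)$, condition \eqref{eq:hypothesis} also holds for $G^*$.
Exchanging $G$ and $G^*$ if necessary, we may assume that $M := \sigma(G) \geq \sigma(G^*)$.
One of $G_{11}$ and $G_{11}^*$ has nonnegative degree, and hence
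\begin{equation} \label{eq:M}
M \geq \hgt(e_1) \geq \hgt(e_\alpha) \geq 1 \qquad (1 \leq \alpha \leq r).
\end{equation}
Put $I = n^2 + 1$ and $J = I + 2n + g + 3$, so that $I + J = N$.

\smallskip
\emph{Step 2: the main terms.}
Write $T^J G = G^+ + G^-$, where $G^+$ involves only nonnegative powers of $T$
and $G^-$ only negative ones. Put
\[
f_\alpha = \sum_\beta G^+_{\alpha \beta}(e_\beta) \in L,
\]
and let $D$ be the least upper bound of the divisors $(f_\alpha)_\infty$.
Choose $(\alpha, \beta)$ attaining the maximum in $\sigma(G)$.
By \eqref{eq:M} we have $\deg G_{\alpha \beta} \geq 0$,
so $\deg G^+_{\alpha \beta} = J + \deg G_{\alpha \beta}$.
Lemma \ref{lem:basis}(\ref{item:orthogonal}) gives
\begin{equation} \label{eq:lower}
\deg D \geq \hgt(f_\alpha) \geq \frac{p^J M}{p r}.
\end{equation}

\smallskip
\emph{Step 3: the remaining terms.}
Put $\mu_\alpha = M / \hgt(e_\alpha) \geq 1$ and
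\[
\Delta = (p^I + 1) \sum_\alpha \mu_\alpha (e_\alpha)_\infty,
\qquad \text{so that} \quad \deg \Delta = r (p^I + 1) M .
\]
For $2 \leq i \leq I$ we have
\[
\Phi_{T^{J + i} G}(e) = \sum_\alpha e_\alpha f_\alpha^{p^i} + \Phi_{T^i G^-}(e).
\]
The last summand is an $\Fp$-linear combination of products $e_\alpha e_\beta^{p^l}$,
where $l < I$ and $T^l$ occurs in $T^{J + i} G_{\alpha \beta}$.
If $l \geq 0$, such a product lies in $L$ and its divisor of poles is at most $\Delta$.
If $l < 0$, it is equivalent to $e_\alpha^{p^{-l}} e_\beta \in L$.
In this case $T^{J + i - l}$ occurs in $(G^*)_{\beta \alpha}$, so
\[
p^{-l} \hgt(e_\alpha) \leq p^{J + i - l} \hgt(e_\alpha) \leq \sigma(G^*) \leq M .
\]
Thus $p^{-l} \leq \mu_\alpha$, and the divisor of poles of $e_\alpha^{p^{-l}} e_\beta$
is again at most $\Delta$.
The same bound holds for the elements of $k e_1 + \dots + k e_r$.

Consequently \eqref{eq:hypothesis} yields equations
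\begin{equation} \label{eq:AS}
\sum_\alpha e_\alpha f_\alpha^{p^i} + \varepsilon_i = w_i^p - w_i \qquad (2 \leq i \leq I),
\end{equation}
with $\varepsilon_i \in L$, $(\varepsilon_i)_\infty \leq \Delta$, and $w_i \in K$.
Each $w_i$ is both separable and purely inseparable over $L$, so $w_i \in L$.

\smallskip
\emph{Step 4: counting zeros of differentials.}
Differentiating \eqref{eq:AS}, we get
\[
\sum_\alpha f_\alpha^{p^i} \, d e_\alpha = - d w_i - d \varepsilon_i .
\]
Let $P$ be a point of the support of $D$.
Let $D_P \geq 1$ and $\Delta_P \geq 0$ be the coefficients of $P$ in $D$ and $\Delta$.
The left side of \eqref{eq:AS} has a pole of order at most $p^i D_P + \Delta_P$ at $P$.
So $w_i$ has a pole of order at most $p^{i-1} D_P + \Delta_P / p$, and
\[
\ord_P \Bigl( \sum_\alpha f_\alpha^{p^i} \, d e_\alpha \Bigr) \geq - p^{i-1} D_P - \Delta_P - 1
\qquad (2 \leq i \leq I).
\]
Let $\Omega$ be the $\Fp$-span of the $d e_\alpha$.
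By Lemma \ref{lem:basis}(\ref{item:independent}), we can apply Lemma \ref{lem:local}
to the $n^2$ integers $2, \dots, I$.
We find $i \geq 2$ and $0 \neq \omega \in \Omega$, both depending on $P$, such that
\[
\ord_P \omega \geq (p^i - p^{i-1}) D_P - \Delta_P - 1 \geq D_P - \Delta_P .
\]
It follows that
\[
D \leq \Delta + \sum_{0 \neq \omega \in \Omega} (\omega)_0 .
\]
For $0 \neq \omega \in \Omega$ we have $(\omega)_\infty \leq 2 \sum_\alpha (e_\alpha)_\infty$.
By \eqref{eq:M}, this gives $\deg (\omega)_0 \leq 2 g - 2 + 2 r M \leq 2 (g + r) M$. Therefore
\begin{equation} \label{eq:upper}
\deg D \leq r (p^I + 1) M + 2 p^r (g + r) M .
\end{equation}

Finally we compare \eqref{eq:lower} with \eqref{eq:upper}.
The factor $M$ cancels.
Using $r \leq n$ and $2 p^n \leq p^I$, we obtain
\[
p^J \leq p n \bigl( 2 n p^I + (g + n) p^I \bigr)
\leq 3 n (n + g) \, p^{I + 1}
< p^2 \cdot p^n \cdot p^{n + g} \cdot p^{I + 1} = p^J .
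\]
This contradiction shows that $G_{11} = 0$.
\end{proof}

\section{Proof of the main theorems} \label{sec:proof}

\subsection{Uniruledness}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The implication (\ref{item:uniruled}) $\Rightarrow$ (\ref{item:curve})
was noted in Section \ref{subsec:uniruled},
and (\ref{item:isotropic}) $\Rightarrow$ (\ref{item:uniruled})
is Proposition \ref{prop:ruling}(\ref{item:ruling}).

Assume (\ref{item:curve}), and let $L = k(C)$ be the function field of the curve.
Since $X \to \bA^n$ is finite, the map gives a vector $x \in L^n \setminus k^n$.
The equations of $X$ show that $\varphi_h(x) \sim 0$ for all $h \in \cH$.
By Lemma \ref{lem:phi}(\ref{item:compare}),
every $b \in B$ satisfies the assumption of Proposition \ref{prop:key}.
The vector $a$ given by that proposition does not depend on $b$, so it is isotropic for $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
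Let $n_0$ be as in Proposition \ref{prop:isotropy}, and let $n \geq n_0$.
Fix an elliptic curve over $\Fp$ and let $U$ be the complement of its origin.
For a finite set $B \subset M_{n_0}(R)$, consider the smooth affine variety
\[
X = X_0(B) \times U^{n - n_0}.
\]
We apply Theorem \ref{thm:criterion}.
If $B$ is isotropic, then $X$ is uniruled.
Otherwise every rational map from $\bP^1$ to $X$ is constant, so $X$ is not uniruled.
An algorithm for uniruledness would therefore decide isotropy, which is impossible.

The field $\Fp(X)$ is given as a finite separable extension of a rational function field.
Computing the minimal polynomial of a primitive element,
we obtain a hypersurface in $\bP^{n+1}_{\Fp}$ birational to $X$.
This proves the second assertion.
\end{proof}

\subsection{Stronger properties}

\begin{proof}[Proof of Theorem \ref{thm:between}]
Suppose that $\cP$ is decidable.
We describe a procedure, recursive in $n$, that decides whether a finite set $B \subset M_n(R)$ is isotropic.
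This will contradict Proposition \ref{prop:isotropy}.

If $n = 0$, the answer is no.
If $n \geq 1$, test whether $X = X_0(B)$ has $\cP$.
If it does, then $X$ is uniruled, and $B$ is isotropic by Theorem \ref{thm:criterion}.

If it does not, then $X$ is not purely inseparably unirational.
By Proposition \ref{prop:ruling}(\ref{item:inseparable}),
every isotropic vector lies in the kernel of some nonzero element $h$ of the finite set $\cH$.
For each such $h$, the kernel is a free $R$-module of rank $n_h < n$.
By the Euclidean algorithm we can compute an $n \times n_h$ matrix $P_h$ whose columns form a basis of it.
Then $B$ is isotropic if and only if one of the sets
\[
\{ P_h^* \, b \, P_h \mid b \in B \} \subset M_{n_h}(R)
\]
is isotropic, and we apply the procedure to each of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(\ref{item:degree})
Fix a hypersurface $Y$ and an integer $m$.
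The assertion that every point of $Y$ lies in the image of a nonconstant morphism $\bP^1 \to Y$
of degree at most $m$ is a first-order sentence about $\Fpbar$.
It can be decided by elimination of quantifiers.
If it holds then $Y$ is uniruled, because these morphisms are parametrized by a scheme of finite type
(see \cite[Section IV.1]{Ko}).
Thus a computable function $\delta$ would make uniruledness decidable, contrary to Theorem \ref{thm:main}.

(\ref{item:Galois})
An algorithm for the first problem, applied to $\Fp(X)$ and $\Fp(u_1, \dots, u_{\dim X})$,
would decide whether $X$ is purely inseparably unirational.
This contradicts Theorem \ref{thm:between}.
By a theorem of Pop \cite{Pop},
two infinite finitely generated fields have isomorphic absolute Galois groups (as profinite groups)
if and only if their perfect closures are isomorphic.
So the second problem is undecidable too.
\end{proof}

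\section{Examples} \label{sec:examples}

For a single quadratic form $Q$ over $\Fp[S]$, let $B_Q$ be the set of Lemma \ref{lem:quadrics},
and put $X_Q = X_0(B_Q)$.
By Theorem \ref{thm:criterion}, $X_Q$ is uniruled if and only if $Q$ has a nontrivial zero over $\Fp(S)$.

\begin{example}[Surfaces]
Let $Q = w_1^2 - c w_2^2$ with $c \in \Fp[S]$.
The surface $X_Q$ is uniruled if and only if $c$ is a square.
For $c = S^2$ the vector ${}^t(T + T^{-1}, 1)$ is isotropic, and so is its multiple ${}^t(T^2 + 1, T)$.
The rational curves of Proposition \ref{prop:ruling} lie over the translates of the plane curve
$t \mapsto (t^{p^2} + t, \, t^p)$.
For $c = S$ there is no rational curve on $X_Q$.
\end{example}

\begin{example}[Threefolds]
Let $p$ be odd, let $\eta \in \Fp$ be a non-square,
and let $Q = w_1^2 - \eta w_2^2 - c w_3^2$ with $0 \neq c \in \Fp[S]$.
Then $Q$ has a nontrivial zero if and only if $c$ is a norm from $\mathbb{F}_{p^2}(S)$.
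Hence the threefold $X_Q$ is uniruled if and only if
every irreducible polynomial of odd degree divides $c$ to an even power.
\end{example}

\begin{example}[The choice of shifts]
Let $p$ and $\eta$ be as in the previous example, and let $b = \mathrm{diag}(1, -\eta)$.
The set $\{b\}$ is not isotropic.
Indeed, if $a_1^* a_1 = \eta a_2^* a_2$ with $a_1$ and $a_2$ coprime,
then setting $T = 1$ shows that $\eta$ is a square.

Now take any finite set of \emph{even} integers $j \geq 0$,
and consider the covering of $\bA^2$ defined by
\[
z_j^p - z_j = \Phi_{T^j b}(x) = x_1^{1 + p^j} - \eta x_2^{1 + p^j}.
\]
Over $\mathbb{F}_{p^2}$, substitute $x_1 = \sqrt{\eta}\, t + y$ and $x_2 = t$.
The terms in $t^{1 + p^j}$ cancel,
and Lemma \ref{lem:linear} shows that the covering is uniruled.
So a large number of shifts $T^j b$ does not by itself suffice for Theorem \ref{thm:criterion}.
The consecutive shifts of Definition \ref{def:X}
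are what force the isotropic vector to have coefficients in $\Fp$.
\end{example}

\end{document}
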